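\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathcal G}
\newcommand{\Res}{\mathcal R}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Hardy uniqueness with measurable coefficients]{Hardy uniqueness principle for the linear Schr\"odinger equation in the plane with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the linear Schr\"odinger equation in the plane with real, time-independent, uniformly elliptic coefficients that are only bounded and measurable. We prove that a solution with sufficiently fast Gaussian decay at two different times vanishes identically. The required rate depends only on the ellipticity constant and the elapsed time. Nothing is assumed about the regularity of the coefficients or their behavior at infinity. When the leading coefficients converge at infinity, however slowly, we obtain Hardy's sharp constant. Both statements are false in dimension three and higher.
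\end{abstract}

\maketitle

\section{Introduction}

Let $\hat f(\xi)=(2\pi)^{-d/2}\int e^{-ix\cdot\xi}f(x)\,dx$ be the Fourier transform on $\R^d$. Hardy's uniqueness principle (HUP) \cite{Hardy} says that the bounds $f=O(e^{-\alpha|x|^2})$ and $\hat f=O(e^{-\beta|\xi|^2})$ force $f=0$ when $\alpha,\beta>0$ and $\alpha\beta>1/4$. Its $L^2$ form \cite{CP} is equivalent to a property of the equation $iu_t+\Delta u=0$: if
\begin{equation}\label{decay}
e^{\alpha|x|^2}u(0)\in L^2,\qquad e^{\beta|x|^2}u(T)\in L^2
\end{equation}
and $\alpha\beta>1/(16T^2)$, then $u\equiv0$. The constant $1/16$ cannot be lowered. Escauriaza, Kenig, Ponce and Vega \cite{EKPV08,EKPV10} extended this to a large class of bounded potentials, which may depend on time.

Much less is known when the leading coefficients vary. Fern\'andez-Bertolin, Grecu and Ignat \cite{FGI} proved the HUP for $iu_t+(\sigma u_x)_x=0$ on the line, where $\sigma$ is a step function with finitely many jumps, and applied it to regular trees. Their threshold involves only the values of $\sigma$ at infinity, and their proof rests on an explicit formula for the propagator. In $\R^d$, Federico, Li and Yu \cite{FLY} treated matrices $\sigma\in C^3$ with $\sup|x||\nabla\sigma|$ small, for solutions that decay faster than every $e^{-k|x|^3}$. They asked whether global smallness can be replaced by a condition at infinity. Fanelli, Song, Wang, Zheng and Zhou \cite{FSWZZ} lowered the power $3$ to any power above $2$ and included magnetic fields, assuming that $\langle x\rangle^3|\nabla^j\sigma|$ is small for $1\le j\le3$. In both papers Gaussian decay is reached only when $\sigma$ also has a block structure.

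In this paper we show that in the plane none of these conditions on $\sigma$ is needed. Consider
\begin{equation}\label{eq}
i\rho(x)u_t+\dv(\sigma(x)\nabla u)-V(x)u=0,\qquad x\in\R^2,\ t\in\R,
\end{equation}
where the symmetric matrix $\sigma$ and the functions $\rho,V$ are real and measurable, and
\begin{equation}\label{ell}
K^{-1}I\le\sigma\le KI,\qquad K^{-1}\le\rho\le K,\qquad V\in L^\infty(\R^2).
\end{equation}
This class contains all periodic and random composites of bounded contrast. Let $H=\rho^{-1}(-\dv\sigma\nabla+V)$ be the self-adjoint operator on $L^2(\rho\,dx)$ with form domain $H^1(\R^2)$. The solutions of \eqref{eq} in $C(\R,L^2)$ are the functions $e^{-itH}u(0)$.

\begin{theorem}\label{main}
There is a constant $\gamma_K$, depending only on $K$, with the following property. Under assumption \eqref{ell}, a solution $u\in C(\R,L^2(\R^2))$ of \eqref{eq} that satisfies \eqref{decay} with $\alpha,\beta>\gamma_K/T$ is identically zero.
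\end{theorem}

The Gaussian scale is optimal, since constant coefficients show that $\gamma_K\ge K^2/4$. The dimension cannot be raised either. For $d\ge3$, Filonov \cite{Fil} constructed a uniformly elliptic operator $\dv\sigma\nabla$ with H\"older continuous coefficients and a compactly supported eigenfunction.

We deduce Theorem \ref{main} from a stationary result. Let $\GG$ be the set of functions $f$ such that $e^{\alpha|x|^2}f\in L^2(\R^2)$ for some $\alpha>0$.

\begin{theorem}\label{source}
Assume \eqref{ell} and let $f\in\GG$, $f\ne0$. Then
\[
\Sigma(f)=\{\lambda\in\R:\ (H-\lambda)v=f\ \text{for some}\ v\in D(H)\cap\GG\}
\]
is a closed set of Lebesgue measure zero.
\end{theorem}

For media that are nearly homogeneous at infinity we recover the sharp constant.

\begin{theorem}\label{sharp}
Let $\alpha,\beta>0$ and $\alpha\beta>1/(16T^2)$. There is $\varepsilon=\varepsilon(\alpha T,\beta T,K)>0$ such that, if \eqref{ell} holds and
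\begin{equation}\label{flat}
|\sigma(x)-I|+|\rho(x)-1|\le\varepsilon\quad\text{outside some compact set},
\end{equation}
then a solution $u\in C(\R,L^2(\R^2))$ of \eqref{eq} that satisfies \eqref{decay} is identically zero.
\end{theorem}

In particular, if $\rho=1$ and $\sigma(x)\to\sigma_\infty I$ as $|x|\to\infty$, the condition is $\alpha\beta>1/(16\sigma_\infty^2T^2)$, as for step functions on the line. The method also applies to the heat equation.

\begin{theorem}\label{heat}
There is $\gamma_K'$, depending only on $K$, such that under \eqref{ell} the conditions $f\in L^2(\R^2)$, $e^{\alpha|x|^2}e^{-TH}f\in L^2(\R^2)$ and $\alpha>\gamma_K'/T$ imply $f=0$.
\end{theorem}

This is the property conjectured by Landis and Oleinik \cite{LO}, here for $L^2$ solutions and time-independent measurable coefficients in the plane. For constant or regular leading coefficients see \cite{EKPV06,WZ}. We do not determine the best values of $\gamma_K$ and $\gamma_K'$, and our proofs need the coefficients to be real and independent of time.

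The usual approach, through logarithmic convexity and space-time Carleman estimates, differentiates the coefficients. We use instead that the logarithm of the tail of $(H-z)^{-1}u(0)$ is subharmonic in $z$. This lets us work with unique continuation estimates at \emph{real} energies only, where a solution can be taken real and the plane can be given a conformal structure adapted to it. Estimates at negative energies show that $\Sigma(u(0))$ contains a half-line. To reach the spectrum we prove that the indicator function of $\Sigma(f)$ belongs to $H^{1/2}_{loc}(\R)$, and so is constant. Here the dimension enters a second time: a disc of radius $R$ has $O(R^2)$ eigenvalues in a bounded interval, which matches the Gaussian scale.

Several of the tools have a long history. The adapted conformal structure goes back to Bers and Nirenberg \cite{BN}; see also \cite{Al,LMNN}. At negative energies we follow the method of Kenig, Silvestre and Wang \cite{KSW} for Landis' conjecture, which Davey and Wang \cite{DW} extended to measurable coefficients. At positive energies we need a Carleman inequality for potentials $W\in L^p$, with $p$ close to $1$, whose constant is $\exp(o(\|W\|_p))$. The estimates of \cite{MZ} give a power of $\|W\|_p$ larger than one in this range, so we prove the inequality here. Its proof uses subharmonic weights attached to a family of discs, in the spirit of \cite{DF,Ch}. Complex analysis in the spectral parameter was used for discrete evolutions in \cite{JLMP}.

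Section \ref{prelim} collects notation and preliminary estimates. Section \ref{evol} derives Theorems \ref{main} and \ref{heat} from Theorem \ref{source}, which is proved in Section \ref{sec-source}. Section \ref{carleman} contains the Carleman inequality and Section \ref{sec-sharp} the proof of Theorem \ref{sharp}. A lemma on subharmonic functions is left to the Appendix.

\section{Notations and Preliminaries}\label{prelim}

We may suppose that $K\ge2$. The change $u(Tt,\sqrt Tx)$ preserves \eqref{ell}, so we take $T=1$. Adding a multiple of $\rho$ to $V$ multiplies the solutions by a function of $t$, so we also take $V\ge0$. Thus $H\ge0$.

We denote by $\|\cdot\|$ the norm of $L^2(\rho\,dx)$ and by $\|\cdot\|_p$ the usual Lebesgue norms, and we put
\[
\|f\|_{(\alpha)}=\|e^{\alpha|x|^2}f\|,\qquad [v]_R=\|\mathbf 1_{\{|x|>R\}}v\|,\qquad
\tau(v)=\liminf_{R\to\infty}\frac1R\log\frac1{[v]_R}.
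\]
Then $v\in\GG$ if and only if $[v]_R\le Ce^{-cR^2}$ for some $c,C>0$. If $v(z)$ is holomorphic with values in $L^2$, then $\log[v(z)]_R$ is subharmonic (possibly $\equiv-\infty$). Equations on open sets are understood in the weak $H^1_{loc}$ sense.

\subsection{Decay estimates}
For $\im k>0$ let $\Res(k)=(H-k^2)^{-1}$, so that $\|\Res(k)\|\le(\im k)^{-2}$. The next lemma is a form of the Combes--Thomas estimate \cite{CT}. Its hypothesis always holds with $\kappa=K$ and $R_0=0$.

\begin{lemma}\label{CT}
Suppose that $\sigma\le\kappa^2\rho I$ for $|x|>R_0$. If $0\le\kappa t<\eta=\im k$ and $R\ge R_0$, then
\[
[\Res(k)f]_R\le\frac{\|f\|_{(\alpha)}}{\eta^2-\kappa^2t^2}\exp\Big(-t(R-R_0)+\frac{t^2}{4\alpha}\Big).
\]
\end{lemma}

\begin{proof}
Let $\psi=t\min\{(|x|-R_0)_+,R-R_0\}$ and $v=e^\psi\Res(k)f$. Testing the equation with $e^\psi\bar v$ gives
\[
\langle e^\psi f,v\rangle=X-Y+2iZ-k^2\|v\|^2,
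\]
where $X=\int(\sigma\nabla v\cdot\nabla\bar v+V|v|^2)$, $Y=\int\sigma\nabla\psi\cdot\nabla\psi\,|v|^2\le\kappa^2t^2\|v\|^2$, and $Z$ is real with $Z^2\le XY$. Writing $k=\xi+i\eta$, we get
\[
-\im\big(\bar k\langle e^\psi f,v\rangle\big)=\eta(X-Y)-2\xi Z+\eta|k|^2\|v\|^2\ge\frac{|k|^2}\eta\big(\eta^2\|v\|^2-Y\big).
\]
Hence $(\eta^2-\kappa^2t^2)\|v\|\le\|e^\psi f\|$. Finally, $\psi\le\alpha|x|^2+t^2/(4\alpha)$.
\end{proof}

The following proposition carries smallness from a large radius to a smaller one. It is proved in Section \ref{carleman}, independently of Sections \ref{evol} and \ref{sec-source}.

\begin{proposition}\label{descent}
There are constants $\Lambda'>\Lambda\ge8$, $0<c_0<1<C_0$ and a nondecreasing function $\omega$ with $\omega(M)=o(M)$ as $M\to\infty$, all depending only on $K$, such that the following holds. Let $\lambda\in\R$, $R>0$, and let $v\in L^2(\R^2)$ solve $(H-\lambda)v=F$ in $\{|x|<\Lambda'R\}$. Suppose that
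\[
\|V-\lambda\rho\|_\infty\le Q,\qquad\|v\|+\alpha^{-1}\|F\|_{(\alpha)}\le B,\qquad\omega(1+QR^2)\le N\le c_0\alpha R^2.
\]
Then
\[
[v]_{\Lambda R}\le3Be^{-\Lambda N/2}\quad\Longrightarrow\quad[v]_R\le3Be^{-N}.
\]
If $\lambda\le0$, the lower bound on $N$ can be replaced by $N\ge C_0(1+\sqrt QR)$.
\end{proposition}

\begin{corollary}\label{negative}
Let $\lambda\le0$, let $(H-\lambda)v=F$ in $\R^2$, and let $Q,B$ be as above. If $\tau(v)>C_0\sqrt Q$, then $v\in\GG$ and
\[
[v]_R\le3Be^{-c_0\alpha R^2}\qquad\text{whenever}\quad c_0\alpha R^2\ge C_0(1+\sqrt QR).
\]
\end{corollary}

\begin{proof}
If $C_0\sqrt Q<L<\tau(v)$, Proposition \ref{descent} with $N=2LR$ and $R$ large gives $\tau(v)\ge2L$. Hence $\tau(v)=\infty$. Now fix $R$ as in the statement and put $N_j=\Lambda^jc_0\alpha R^2$. The bound $[v]_{\Lambda^jR}\le3Be^{-N_j}$ holds for large $j$, and the proposition carries it from $j+1$ to $j$, down to $j=0$.
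\end{proof}

\subsection{Isothermal coordinates}\label{iso}
Let $v$ be a real solution of $(H-\lambda)v=F$ in an open set $O$, with $\lambda\in\R$. Where $\nabla v\ne0$, write $\sigma=(\sigma_{jk})$ in the orthonormal basis $e=\nabla v/|\nabla v|$, $e^\perp$, and define $\tilde\sigma$ by replacing $\sigma_{22}$ with $(1+\sigma_{12}^2)/\sigma_{11}$. At all other points of the plane put $\tilde\sigma=I$. Then
\[
\tilde\sigma\nabla v=\sigma\nabla v\ \text{ in }O,\qquad\det\tilde\sigma=1.
\]
Since $I+\sigma^2\le(K+K^{-1})\sigma$, the trace $(1+|\sigma e|^2)/(\sigma e\cdot e)$ of $\tilde\sigma$ is at most $K+K^{-1}$. Therefore $K^{-1}I\le\tilde\sigma\le KI$.

We identify $\R^2$ with $\CC$ and use the following standard facts \cite[Chapters 3, 5 and 16]{AIM}. There is a $K$-quasiconformal homeomorphism $\chi$ of $\CC$, fixing $0$ and $1$, with $D\chi\,\tilde\sigma\,D\chi^T=(\det D\chi)I$. Composition with $\chi$ preserves $H^1_{loc}$ and turns the Dirichlet form of $\tilde\sigma$ into that of the Laplacian. Moreover:
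\begin{enumerate}
\item[(Q1)] $C_K^{-1}\min\{|x|^K,|x|^{1/K}\}\le|\chi(x)|\le C_K\max\{|x|^K,|x|^{1/K}\}$.
\item[(Q2)] For some $p=p(K)\in(1,2)$, the Jacobians of $\chi$ and $\chi^{-1}$ are bounded in $L^p(\{|x|<r\})$ in terms of $K$ and $r$.
\item[(Q3)] Normalized maps whose distortion tends to $1$ converge locally uniformly to the identity.
\end{enumerate}
Let $J$ be the Jacobian of $\chi^{-1}$. In $\chi(O)$, the function $w=v\circ\chi^{-1}$ solves
\begin{equation}\label{flat-eq}
\Delta w-Ww=-F_1,\qquad W=J\cdot(V-\lambda\rho)\circ\chi^{-1},\quad F_1=J\cdot(\rho F)\circ\chi^{-1}.
\end{equation}
From now on we fix the exponents
\[
s=\frac{2p}{p-1},\qquad\frac1q=\frac1{p_0}+\frac1s,
\]
where $p_0<p$ is so close to $p$ that $q>1$. By (Q2) and the inequalities of H\"older and Sobolev, for every annulus $E\Subset O$,
\begin{equation}\label{transfer}
\begin{gathered}
\|v\|_{L^2(E)}\le C\|w\|_{L^s(\chi(E))},\qquad\|w\|_{H^1(\chi(E))}\le C\|v\|_{H^1(E)},\\
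\|F_1\|_{L^q(\chi(E))}\le C\|F\|_{L^2(E)},
\end{gathered}
\end{equation}
with $C=C(K,E)$. Elliptic regularity gives $w\in W^{2,q}_{loc}$.

\section{Evolution equations with measurable coefficients}\label{evol}

\subsection{The Schr\"odinger equation}
Write $u_0=u(0)$ and $u_1=u(1)$, and normalize so that $\|u_0\|_{(\alpha)}+\|u_1\|_{(\beta)}\le1$. The function
\[
\tilde u(z)=i\int_0^1e^{itz}u(t)\,dt
\]
is entire, $\|\tilde u(z)\|\le e^{|\im z|}$, and $(H-z)\tilde u(z)=u_0-e^{iz}u_1$. Hence
\begin{equation}\label{identity}
\Res(k)u_0=\tilde u(k^2)+e^{ik^2}\Res(k)u_1,\qquad\im k>0.
\end{equation}

\begin{lemma}\label{apriori}
For any $\alpha,\beta>0$ there are $c,C>0$, depending only on $\alpha,\beta,K$, such that $[\tilde u(z)]_R\le Ce^{-cR^2}$ for $|z|\le cR^2$. In particular, $\tilde u(z)\in\GG$ for every $z$.
\end{lemma}

\begin{proof}
Let $\delta>0$. We may suppose $\delta R\ge1$. For $k=\delta Re^{i\theta}$, $0<\theta<\pi$, identity \eqref{identity} and Lemma \ref{CT} with $t=\im k/(2K)$ give
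\[
\log[\tilde u(k^2)]_R\le C+2\log\frac1{\sin\theta}+C\delta^2R^2-\frac{\delta R^2\sin\theta}{2K}.
\]
The points $k^2$ cover the circle $|z|=\delta^2R^2$ except for one point. At the points $|z|\le\delta^2R^2/2$ the Poisson kernel of this circle lies between $1/3$ and $3$. There, by subharmonicity, $\log[\tilde u(z)]_R\le C+C\delta^2R^2-c'\delta R^2$ with $c'=c'(K)>0$. It remains to take $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may take $\alpha=\beta\ge1$. Put $L=\sqrt\alpha R$. The constants $r,c_1,c_2$ below depend only on $K$, whereas ``$R$ large'' may depend on all the data.

For $0\le\mu\le L^2$ we apply Corollary \ref{negative} to $\tilde u(-\mu)$, which belongs to $\GG$ by Lemma \ref{apriori}. For large $R$ we can use $B=2$ and $Q=2KL^2$, so that $\sqrt QR=L^2\sqrt{2K/\alpha}$. If $\alpha$ is large in terms of $K$, we obtain for large $R$
\[
[\tilde u(-\mu)]_R\le6e^{-c_0L^2},\qquad0\le\mu\le L^2.
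\]
The subharmonic function $\zeta\mapsto L^{-2}\log[\tilde u(L^2\zeta^2)]_R$ is therefore at most $1$ in the unit disc and at most $-c_0/2$ on the segment $[0,i]$. By the two-constants theorem it is at most $-c_0/4$ in a disc $|\zeta-i/2|\le3r$, with $0<r<1/16$.

Let $k_0=L(i/2+2r)$. On the disc $|k-k_0|\le rL$ we have $\im k^2\ge rL^2/2$. Both terms on the right of \eqref{identity} are thus small there, and
\[
\log[\Res(k)u_0]_R\le-c_1L^2,\qquad|k-k_0|\le rL.
\]
The left side is subharmonic and nonpositive in the half-plane $\im k>1$. The Green function of this half-plane with pole $k_0$ is
\[
G(k)=\frac12\log\Big(1+\frac{4(\im k-1)(\im k_0-1)}{|k-k_0|^2}\Big),
\]
and $G\le\log(2/r)$ on $|k-k_0|=rL$. The maximum principle gives $\log[\Res(k)u_0]_R\le-c_1L^2G(k)/\log(2/r)$ outside that disc. For fixed $\eta>1$ and large $R$ we have $G(i\eta)\ge(\eta-1)/L$. Consequently
\[
\tau\big(\Res(i\eta)u_0\big)\ge c_2\sqrt\alpha\,(\eta-1).
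\]
If $c_2\sqrt\alpha>C_0\sqrt K$, the right side exceeds $C_0(K\eta^2+\|V\|_\infty)^{1/2}$ for all large $\eta$. By Corollary \ref{negative}, $\Sigma(u_0)$ then contains a half-line, and Theorem \ref{source} gives $u_0=0$.
\end{proof}

\subsection{The heat equation}
\begin{proof}[Proof of Theorem \ref{heat}]
Let $g=e^{-H}f$, $\alpha\ge2$ and $\|f\|+\|g\|_{(\alpha)}\le1$. For $\psi=b\min\{|x|,R\}$, the energy identity gives $\|e^\psi e^{-tH}g\|\le e^{K^2b^2t}\|e^\psi g\|$. Optimizing in $b>0$, we find
\[
\log[e^{-tH}f]_R\le-\frac{\alpha R^2}{4K^2+1},\qquad1\le t\le1+1/\alpha.
\]
The left side is subharmonic and nonpositive for $\re t>0$. We compare it with the Green potential $\alpha\int_1^{1+1/\alpha}\log|(t+t')/(t-t')|\,dt'$, which is at most $C\log\alpha$ everywhere and at least $c/t$ for real $t\ge1$. This gives
\[
[e^{-tH}f]_R\le e^{-AR^2/t}\quad(t\ge1),\qquad A=c(K)\,\alpha/\log\alpha.
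\]
Since $(H+\mu)^{-1}g=\int_1^\infty e^{-\mu(t-1)}e^{-tH}f\,dt$ and $\mu t/2+AR^2/t\ge R\sqrt{2A\mu}$, we have $\tau((H+\mu)^{-1}g)\ge\sqrt{2A\mu}$. If $2A>C_0^2K$, Corollary \ref{negative} shows that $\Sigma(g)$ contains a half-line. Hence $g=0$, and so $f=0$.
\end{proof}

\section{Proof of Theorem \ref{source}}\label{sec-source}

\begin{lemma}\label{noeigen}
The operator $H$ has no eigenfunction in $\GG$.
\end{lemma}

\begin{proof}
Suppose that $(H-\lambda)v=0$, $\|v\|=1$ and $[v]_r\le e^{-\epsilon r^2}$ for large $r$. As $F=0$, Proposition \ref{descent} applies with $B=1$ and no upper bound on $N$. Fix $R>0$ and put $N_j=\max\{\Lambda^jN,\epsilon\Lambda^{2j}R^2\}$, so that $N_{j+1}\ge\Lambda N_j$. Since $\omega(M)=o(M)$, for $N$ large enough we have $N_j\ge\omega(1+Q\Lambda^{2j}R^2)$ for all $j\ge0$. The bound $[v]_{\Lambda^jR}\le3e^{-N_j}$ holds for large $j$, hence for $j=0$. Letting $N\to\infty$ and then $R\to0$, we get $v=0$, a contradiction.
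\end{proof}

Fix $f\ne0$ with $\|f\|_{(\alpha)}<\infty$ and a compact interval $I$. We write $\Sigma=\Sigma(f)$, $R_n=\Lambda^n$ and $\gamma=c_0\alpha$. For $\lambda\in\Sigma$ let $v_\lambda\in\GG$ be the solution of $(H-\lambda)v_\lambda=f$, which is unique by Lemma \ref{noeigen}.

\begin{lemma}\label{dichotomy}
\textup{(i)} The set $\Sigma\cap I$ is closed. There is $C$ such that $\|v_\lambda\|\le C$ and $[v_\lambda]_{R_n}\le Ce^{-\gamma R_n^2}$ for all $\lambda\in\Sigma\cap I$ and $n\ge1$.

\textup{(ii)} If $\lambda\in I\setminus\Sigma$ and, for large $n$, $v_n\in L^2(\R^2)$ solves $(H-\lambda)v_n=f$ in $\{|x|<\Lambda'R_n\}$, then $\liminf_nR_n^{-2}\log[v_n]_{R_n}\ge0$.
\end{lemma}

\begin{proof}
Let $Q=\max_{\lambda\in I}\|V-\lambda\rho\|_\infty$ and $B(v)=\|v\|+\alpha^{-1}\|f\|_{(\alpha)}$. Choose $j_0$ with $\gamma R_j^2\ge\omega(1+QR_j^2)$ for $j\ge j_0$. Given $\epsilon>0$, choose $m$ with $\epsilon\Lambda^m\ge\gamma$.

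Suppose that $\lambda\in I$, that $(H-\lambda)v=f$ in $\{|x|<\Lambda'R_n\}$, and that $[v]_{R_n}\le3B(v)e^{-\epsilon R_n^2}$. The numbers $N_j=\min\{\gamma,\epsilon\Lambda^{n-j}\}R_j^2$ satisfy $N_{j+1}\ge\Lambda N_j$. If $n$ is large in terms of $\epsilon$, they are admissible in Proposition \ref{descent} at the radii $R_j$, $j_0\le j\le n$. Thus
\begin{equation}\label{tails}
[v]_{R_j}\le3B(v)e^{-\gamma R_j^2},\qquad j_0\le j\le n-m.
\end{equation}
Note that $j_0$ and $\gamma$ do not depend on $\epsilon$.

Now take $\lambda_k\to\lambda$ in $I$ and functions $v^k$ that solve $(H-\lambda_k)v^k=f$ in discs exhausting the plane. Assume that for each $j\ge j_0$ the bound in \eqref{tails} holds for $v^k$ when $k$ is large. By Caccioppoli's inequality and Rellich's theorem, a subsequence of $v^k/B(v^k)$ converges in $L^2(\R^2)$ to an element of $\GG$. If $B(v^k)\to\infty$, the limit is an eigenfunction of norm one, contrary to Lemma \ref{noeigen}. The same applies to every subsequence. Hence $B(v^k)$ is bounded, and passing to the limit shows that $\lambda\in\Sigma$.

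For $\lambda\in\Sigma\cap I$, the function $v_\lambda$ satisfies the hypothesis of \eqref{tails} for some $\epsilon>0$ and all large $n$. It therefore satisfies the bound for every $j\ge j_0$, and (i) follows from the previous paragraph. If the conclusion of (ii) failed, then \eqref{tails} would apply to infinitely many $v_n$ with a fixed $\epsilon$, and we would get $\lambda\in\Sigma$.
\end{proof}

\begin{lemma}\label{zeroone}
One of the sets $I\cap\Sigma$ and $I\setminus\Sigma$ has measure zero.
\end{lemma}

\begin{proof}
Let $H_n$ be the Dirichlet realization of $H$ in $\{|x|<\Lambda'R_n\}$, and let $v_n(z)=(H_n-z)^{-1}f$, extended by zero. By the min-max principle and comparison with the Laplacian, $H_n$ has $O(R_n^2)$ eigenvalues in any fixed bounded set. Define
\[
U_n(z)=\max\Big\{0,\ \frac\gamma2+R_n^{-2}\log[v_n(z)]_{R_n}\Big\},\qquad T_n=\min\Big\{U_n,\frac\gamma4\Big\}.
\]
Since $v_n$ is meromorphic, $T_n$ extends continuously to $\CC$.

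\medskip
\underline{Step 1}: $T_n\to\frac\gamma4\mathbf 1_{I\setminus\Sigma}$ almost everywhere on $I$.

By the Borel--Cantelli lemma, almost every $\lambda\in I$ is at distance at least $R_n^{-3}$ from the spectrum of $H_n$ for all large $n$. Fix such a $\lambda$. If $\lambda\notin\Sigma$, the claim follows from Lemma \ref{dichotomy}(ii). If $\lambda\in\Sigma$, take a cutoff $\zeta$ equal to $1$ for $|x|\le2R_n$ and to $0$ for $|x|\ge3R_n$. In the disc,
\[
(H-\lambda)\big(v_n(\lambda)-\zeta v_\lambda\big)=(H-\lambda)\big((1-\zeta)v_\lambda\big).
\]
By Lemma \ref{dichotomy}(i) and Caccioppoli's inequality, $\|(1-\zeta)v_\lambda\|_{H^1}\le Ce^{-\gamma R_n^2}$. The operator $(H_n-\lambda)^{-1}$ maps the dual of the form domain of $H_n$ into $L^2$ with norm $O(R_n^3)$. Hence $[v_n(\lambda)]_{R_n}\le CR_n^3e^{-\gamma R_n^2}$, and $T_n(\lambda)=0$ for large $n$.

\medskip
\underline{Step 2}: $T_n$ is bounded in $H^1(D)$, where $D\subset\CC$ is an open disc containing $I$.

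Let $P_n=R_n^{-2}\sum_j\log|z-\lambda_j|$, the sum being over the eigenvalues of $H_n$ in $2D$. The poles of $v_n$ are simple, so $U_n+P_n$ is the maximum of two subharmonic functions in $2D$. Thus $\Delta U_n\ge-\Delta P_n$ there, and the positive measures $\Delta P_n$ have bounded mass. Also, $U_n$ is bounded in $L^1(2D)$, because $\|v_n(z)\|\le\|f\|/|\im z|$.

Fix $\xi\in C_c^\infty(2D)$ with $0\le\xi\le1$ and $\xi=1$ on $D$. Let $U\ge0$ be a mollification of $U_n$, let $T=\min\{U,\gamma/4\}$, and put $\Xi(t)=\int_0^t\min\{t',\gamma/4\}\,dt'$. Then
\[
\int\xi|\nabla T|^2=\int\xi\,\nabla T\cdot\nabla U=-\int\xi T\Delta U+\int\Xi(U)\Delta\xi
\le\frac\gamma4\int\Delta P_n+C\|U_n\|_{L^1(2D)}.
\]
The right side is bounded independently of $n$ and of the mollification. This proves the claim.

\medskip
\underline{Step 3}: By the trace theorem, the restrictions of the continuous functions $T_n$ to $I$ are bounded in $H^{1/2}(I)$. Step 1 and Fatou's lemma give
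\[
\int_I\int_I\frac{|\mathbf 1_\Sigma(\lambda)-\mathbf 1_\Sigma(\lambda')|}{|\lambda-\lambda'|^2}\,d\lambda\,d\lambda'<\infty.
\]
A measurable function on an interval for which this integral is finite is constant almost everywhere \cite{Br}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{source}]
The set $\Sigma$ is closed by Lemma \ref{dichotomy}. If it had positive measure, Lemma \ref{zeroone}, applied to large intervals, would give $\Sigma=\R$. Let $\mu_f$ be the spectral measure of $f$. From $f=(H-\lambda)v_\lambda$ we get
\[
\mu_f([\lambda-\epsilon,\lambda+\epsilon])\le\epsilon^2\|v_\lambda\|^2\le C\epsilon^2,\qquad\lambda\in I.
\]
Covering $I$ by $O(1/\epsilon)$ such intervals, we find $\mu_f(I)=0$. As $I$ is arbitrary, $f=0$, a contradiction.
\end{proof}

\section{A Carleman Inequality}\label{carleman}

In this section $\Omega=\{a<|y|<1\}$ with $0<a<1/2$, and $W$ is a real function on $\CC$ with $\|W\|_p\le M$, where $M\ge a^{-2}$. The exponents $1<q<p_0<p<2<s$ are those of Section \ref{iso}. We write $\Delta=4\partial\dbar$ and denote by $\mathcal CF=F*(\pi y)^{-1}$ the Cauchy transform. By Young's inequality, if $F$ is supported in a disc $D$ of radius $r$, then
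\begin{equation}\label{young}
\|\mathcal CF\|_{L^2(2D)}\le Cr^{2-2/q}\|F\|_q.
\end{equation}

\begin{lemma}[Carleman inequality]\label{carl}
There is a nondecreasing function $\omega_0(M)=o(M)$, depending only on $a$ and the exponents, such that
\begin{equation}\label{carl-ineq}
\big\||y|^nw\big\|_s\le e^{\omega_0(M)}\big\||y|^n(\Delta-W)w\big\|_q
\end{equation}
for all integers $n\ge0$ and all real $w\in W^{2,q}$ with compact support in $\Omega$. If $W\ge0$, then $\omega_0(M)$ can be replaced by $C\sqrt M$.
\end{lemma}

We shall use two classical consequences of integration by parts. Let $v,G\in H^1$ have compact support, with $v$ real, and let $\phi$ be a real $C^1$ function with $\Delta\phi$ bounded near these supports. Then
\begin{align}
\int e^{2\phi}|\nabla v|^2&=\int|\nabla(e^\phi v)|^2+\int(|\nabla\phi|^2+\Delta\phi)e^{2\phi}v^2,\label{hardy-id}\\
\int(\Delta\phi)e^{2\phi}|G|^2&\le2\int e^{2\phi}|\dbar G|^2.\label{dbar}
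\end{align}
The second holds because $P=\dbar-(\dbar\phi)$ satisfies $P^*P-PP^*=\frac12\Delta\phi$.

We also need discs on which $W$ is small. Let $W_1=|W|+M\mathbf 1_{\{|y|<3\}}$ and define $\ell(y)>0$ by
\[
\ell(y)^{2-2/p_0}\|W_1\|_{L^{p_0}(D(y,\ell(y)))}=1.
\]
The function $\ell$ is $1$-Lipschitz, and $\ell\le M^{-1/2}\le a$ on $\overline\Omega$. Since $\ell^{-2p_0}$ is bounded by $\pi$ times the maximal function of $W_1^{p_0}$, we have $\|\ell^{-2}\|_p\le CM$.

Given $0<\delta\le1/100$, Vitali's lemma provides finitely many discs $D_j=D(y_j,r_j)$, with $y_j\in\overline\Omega$ and $r_j=\delta\ell(y_j)$, that cover $\overline\Omega$ and such that the discs $\frac15D_j$ are disjoint. The discs $4D_j$ lie in $\{a/2<|y|<2\}$. They have bounded overlap, and two that meet have comparable radii, with absolute constants. With $\Theta=\sum_jr_j^{-2}\mathbf 1_{2D_j}$ we have
\begin{equation}\label{discs}
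r_j^{2-2/p_0}\|W\|_{L^{p_0}(4D_j)}\le\delta^{2-2/p_0},\qquad\Theta\ge M\ \text{on }\Omega,\qquad\|\Theta\|_p\le C\delta^{-2}M.
\end{equation}

\begin{lemma}\label{similarity}
Let $h>0$ solve $\Delta h=Wh$ in $\{a/2<|y|<2\}$, let $w$ be as in Lemma \ref{carl}, and put $g=h\,\partial(w/h)$ and $\nu=1-1/p_0$. There is a function $S$ on $\CC$, holomorphic for $|y|>1$ and vanishing at infinity, such that
\begin{equation}\label{S-bounds}
\|\nabla\log h\|_{L^{2p_0}(\Omega)}+\|S\|_{C^{0,\nu}(\CC)}\le C\sqrt M,\qquad|S(0)|\le\frac1{2\pi}\int_\Omega\frac{|\nabla\log h|}{|y|},
\end{equation}
and, for every $\Psi$ holomorphic in the unit disc,
\begin{equation}\label{S-ineq}
\|\Psi e^Sg\|_2\le C\|\Psi e^S(\Delta-W)w\|_q.
\end{equation}
The constants do not depend on $a$.
\end{lemma}

\begin{proof}
Take $\delta=1/100$. After rescaling $4D_j$ to unit size, the potential is bounded in $L^{p_0}$ by \eqref{discs}. Harnack's inequality, the interior $W^{2,p_0}$ estimate and the embedding $W^{1,p_0}\subset L^{2p_0}$ give $\int_{D_j}|\nabla\log h|^{2p_0}\le Cr_j^{2-2p_0}$. The sum over $j$ is at most $C\int\Theta^{p_0}\le CM^{p_0}$.

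Let $b=\partial\log h$. Then $\dbar b=W/4-|b|^2$ and $g=\partial w-bw$. Since $w$ is real,
\[
\dbar g+b\bar g=\tfrac14(\Delta-W)w.
\]
Put $S=\mathcal C(\mathbf 1_\Omega\,b\,\bar g/g)$, where $\bar g/g=0$ on $\{g=0\}$. The bounds \eqref{S-bounds} hold because $2|b|=|\nabla\log h|$ and $\mathcal C$ maps $L^{2p_0}$ of the unit disc into $C^{0,\nu}(\CC)$. The compactly supported function $\Psi e^Sg$ satisfies $\dbar(\Psi e^Sg)=\frac14\Psi e^S(\Delta-W)w$. It is therefore the Cauchy transform of the right side, and \eqref{young} gives \eqref{S-ineq}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{carl}]
Suppose first that $W\ge0$. The solution of $\Delta h=Wh$ in $\{|y|<2\}$ with boundary value $1$ is positive. By \eqref{S-bounds} and Morrey's inequality, $|S|$ and the oscillation of $\log h$ on $\Omega$ are at most $C\sqrt M$. Sobolev's inequality and \eqref{hardy-id} with $\phi=n\log|y|$ give
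\[
\big\||y|^nw/h\big\|_s\le C\big\||y|^n\nabla(w/h)\big\|_2=2C\big\||y|^ng/h\big\|_2.
\]
We conclude by \eqref{S-ineq} with $\Psi=y^n$.

For general $W$ we modify the weight. Let $0<\epsilon<1$, and let $m^*\ge1$ be an absolute constant, fixed in Step 2. Given numbers $m_j\in[\epsilon,m^*]$, put
\[
\mu=\sum_jm_jr_j^{-2}\mathbf 1_{2D_j},\qquad\phi_1=\frac1{2\pi}\log|\cdot|*\mu,\qquad\phi=n\log|y|+\phi_1.
\]
Let $0\le\zeta_j\le1$ be smooth, supported in $2D_j$ and equal to $1$ on $D_j$, with $|\nabla\zeta_j|\le2/r_j$.

\medskip
\underline{Step 1}: With a constant that depends only on $m^*$ and $q$,
\begin{equation}\label{step1}
\int\mu e^{2\phi}|\nabla w|^2\le C\sum_jr_j^{2-4/q}\|e^\phi\Delta w\|_{L^q(D_j)}^2.
\end{equation}
Write $\frac14\Delta w=\sum F_j$, where the $F_j$ are the restrictions of $\frac14\Delta w$ to disjoint subsets of the discs $D_j$. On $3D_j$ we have $0\le\Delta\phi\le Cm^*r_j^{-2}$. Subtracting a Green potential, we find $\Psi_j$ holomorphic on $3D_j$ with $|\phi-\re\Psi_j|\le Cm^*$. Put $G_j=e^{-\Psi_j}\mathcal C(e^{\Psi_j}F_j)$. Then $\dbar G_j=F_j$ and, by \eqref{young},
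\[
\|e^\phi G_j\|_{L^2(2D_j)}\le Cr_j^{2-2/q}\|e^\phi F_j\|_q.
\]
The function $G=\partial w-\sum\zeta_jG_j$ has compact support and $\dbar G=-\sum G_j\dbar\zeta_j\in L^2$, so $G\in H^1$. Both $\int\mu e^{2\phi}|\sum\zeta_jG_j|^2$ and $\int e^{2\phi}|\dbar G|^2$ are bounded by the right side of \eqref{step1}. As $|\nabla w|=2|\partial w|$, the claim follows from \eqref{dbar}.

\medskip
\underline{Step 2}: Choice of the weight. We want $m_j$ to be large only where $\nabla\phi$ is small. Let $\theta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a small $\eta>0$, let $t_j$ be the mean value of $\theta(\eta r_j|\nabla\phi|)$ over $2D_j$. It depends continuously on the vector $(m_j)$. By Brouwer's fixed point theorem we can choose this vector so that
\begin{equation}\label{fixed}
m_j=\epsilon+(m^*-\epsilon)\min\{1,t_j/\eta\}\qquad\text{for all }j.
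\end{equation}
Put
\[
E_j=\int e^{2\phi}|\nabla(\zeta_jw)|^2,\qquad I_j(t)=r_j^{-4/t}\|e^\phi\zeta_jw\|_t^2.
\]
By \eqref{hardy-id} and Sobolev's inequality, $m_jI_j(2)\le E_j$ and $I_j(t)\le C_tE_j$ for $2\le t<\infty$. We claim that, if $\eta$ is small in terms of $\epsilon$, then
\begin{equation}\label{local}
m_jE_j\ge(m^*)^2I_j(2),\qquad m_jE_j\ge C_s^{-1}I_j(s).
\end{equation}
If $t_j\ge\eta$, then $m_j=m^*$ and this is clear. If $t_j<\eta$, then $|\nabla\phi|\ge1/(\eta r_j)$ on $2D_j$ outside a set of measure at most $\eta|2D_j|$. We use H\"older's inequality on that set and \eqref{hardy-id} on its complement, and obtain
\[
I_j(2)\le C\eta^{1/2}I_j(4)+\eta^2E_j\le C\eta^{1/2}E_j.
\]
Interpolation with $I_j(2s)\le CE_j$ gives $I_j(s)\le C\eta^cE_j$ for some $c>0$. Since $m_j\ge\epsilon$, \eqref{local} follows.

On the other hand, $E_j\le\int_{2D_j}e^{2\phi}(2|\nabla w|^2+8r_j^{-2}w^2)$. The discs $D_j$ cover the support of $w$, so
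\[
\sum_jr_j^{-2}m_jE_j\le2\int\mu e^{2\phi}|\nabla w|^2+C'm^*\sum_jr_j^{-2}I_j(2)
\]
with an absolute constant $C'\ge1$. We take $m^*=2C'$ and absorb the last sum by \eqref{local}. Together with \eqref{step1} this gives
\[
\sum_jr_j^{-2}I_j(s)\le C\sum_jr_j^{2-4/q}\|e^\phi\Delta w\|_{L^q(D_j)}^2,
\]
where $C$ depends neither on $\epsilon$ nor on $\delta$. By H\"older's inequality and \eqref{discs},
\[
r_j^{2-4/q}\|e^\phi Ww\|_{L^q(D_j)}^2\le\delta^{4-4/p_0}r_j^{-2}I_j(s).
\]
We now fix $\delta$, independently of $\epsilon$, so small that $\Delta$ can be replaced by $\Delta-W$ in the previous inequality. By \eqref{discs}, $1\le r_j^{-1}\le CM^C$. Since $q\le2\le s$, we arrive at
\begin{equation}\label{step2}
\|e^\phi w\|_s\le CM^C\|e^\phi(\Delta-W)w\|_q.
\end{equation}

\medskip
\underline{Step 3}: Size of the correction $\phi_1$. Keep $\epsilon$ and $\eta$ fixed, and let
\[
Z=\{y:\ \Theta(y)>0,\ |\nabla\phi(y)|\le2\eta^{-1}\Theta(y)^{1/2}\}.
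\]
We claim that $|Z|\to0$ as $M\to\infty$, uniformly in $W$, $n$ and the choices made above. Take any sequence of such data with $M\to\infty$. By \eqref{discs} we may pass to a subsequence along which $\mu/M$ converges weakly in $L^p$ and $n/M\to n_*\in[0,\infty]$. Then $\phi_1/M$ converges weakly in $W^{2,p}(\Omega)$ and strongly in $W^{1,1}(\Omega)$ to a function $\phi_*$ with $\Delta\phi_*\ge\epsilon$ in $\Omega$. Moreover, $\Theta^{1/2}/M\to0$ in measure and $|Z\setminus\Omega|\to0$.

If $n_*=\infty$, then $|\nabla\phi|/M\to\infty$ in measure on $\Omega$, and the claim follows. Otherwise $\nabla\phi/M\to\nabla\Phi$ in measure, where $\Phi=n_*\log|y|+\phi_*\in W^{2,p}(\Omega)$. The derivatives of a Sobolev function vanish almost everywhere on its zero set, so $\Delta\Phi=0$ almost everywhere on $\{\nabla\Phi=0\}$. As $\Delta\Phi\ge\epsilon$, this set is null, and again $|Z|\to0$.

Write $\mu=\epsilon\Theta+\mu'$, so that $0\le\mu'\le m^*\Theta$. By \eqref{fixed},
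\[
\|\mu'\|_1\le\frac{m^*}\eta\int_Z\Theta\le\frac{m^*}\eta\|\Theta\|_p|Z|^{1-1/p}=o(M).
\]
Since $\|\mu'\|_p\le CM$, interpolation gives $\|\mu'\|_{p_0}=o(M)$. Therefore
\[
\sup_\Omega|\phi_1|\le C\|\mu\|_{p_0}\le C\epsilon M+o(M),
\]
with $C$ independent of $\epsilon$. By \eqref{step2}, inequality \eqref{carl-ineq} holds with the constant $e^{C\epsilon M}$ for $M\ge M_0(\epsilon)$. The best constant in \eqref{carl-ineq} is nondecreasing in $M$, and $\epsilon$ is arbitrary. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{descent}]
We first show that, under either lower bound on $N$,
\begin{equation}\label{three}
[v]_R\le e^{-N}\|v\|+e^{(\Lambda/2-2)N}\big([v]_{\Lambda R}+R^2[F]_{R/\Lambda}\big).
\end{equation}
A dilation, which multiplies $Q$ and $F$ by $R^2$, reduces this to $R=1$. Let $v$ be real, and let $\chi$ and $w$ be as in Section \ref{iso}. Put $a_1=1/(8C_K)$ and $a_2=C_K(2\Lambda)^K$. If $\Lambda$ and then $\Lambda'$ are large, (Q1) gives the following implications for $y=\chi(x)$:
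\begin{gather*}
1\le|x|\le2\Lambda\ \Rightarrow\ 8a_1\le|y|\le a_2,\qquad|y|<8a_1\ \Rightarrow\ |x|<1,\\
|y|>a_2\ \Rightarrow\ |x|>2\Lambda,\qquad a_1<|y|<2a_2\ \Rightarrow\ 2/\Lambda<|x|<\Lambda'/2.
\end{gather*}
Let $\zeta$ be a cutoff supported in $\{a_1<|y|<2a_2\}$ and equal to $1$ on $\{2a_1\le|y|\le a_2\}$. We apply Lemma \ref{carl}, dilated by $2a_2$, to $\zeta w$. By (Q2) we can take $M=C(1+Q)$, and by \eqref{flat-eq}
\[
(\Delta-W)(\zeta w)=-\zeta F_1+2\nabla\zeta\cdot\nabla w+w\Delta\zeta.
\]
Caccioppoli's inequality bounds the $H^1$ norm of $v$ on $\{2/\Lambda<|x|<1\}$ by $C\sqrt M(\|v\|+[F]_{1/\Lambda})$, and its $H^1$ norm on $\{2\Lambda<|x|<\Lambda'/2\}$ by $C\sqrt M([v]_\Lambda+[F]_{1/\Lambda})$. With \eqref{transfer} we obtain, for every integer $n\ge0$,
\[
\|\mathbf 1_{\{1<|x|<\Lambda\}}v\|\le C\sqrt Me^{\omega_0(M)}\Big(4^{-n}\|v\|+(a_2/a_1)^n\big([v]_\Lambda+[F]_{1/\Lambda}\big)\Big).
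\]
This extends to complex $v$ by taking real and imaginary parts. If $\lambda\le0$, then $W\ge0$ and $\omega_0(M)$ can be replaced by $C\sqrt M$.

Since $\log(a_2/a_1)=O(\log\Lambda)$, we can fix $\Lambda$ so that $2+3\log(a_2/a_1)\le\Lambda/2-2$. We then define $\omega$ and $C_0$ so that the lower bounds on $N$ make $e^N$ larger than $2\Lambda^2$ and than the factor in front of the parenthesis. The choice $n=\lceil2N\rceil\le3N$ gives \eqref{three}.

Finally, put $c_0=\Lambda^{-3}$. For $N\le c_0\alpha R^2$,
\[
R^2[F]_{R/\Lambda}\le B\alpha R^2e^{-\alpha R^2/\Lambda^2}\le2\Lambda^2Be^{-\alpha R^2/(2\Lambda^2)}\le2\Lambda^2Be^{-\Lambda N/2}.
\]
Under the hypotheses of the proposition, each of the three terms in \eqref{three} is thus at most $Be^{-N}$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{sec-sharp}

We first show that, under \eqref{flat}, the constant $C_0$ in the hypothesis of Corollary \ref{negative} can be taken close to $1$.

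\begin{lemma}\label{rate}
For every $\theta\in(0,1)$ there is $\varepsilon=\varepsilon(\theta,K)>0$ with the following property. Assume \eqref{flat}. Let $\lambda\le0$ and $Q>0$ be such that $V-\lambda\rho\le KQ$ everywhere and $V-\lambda\rho\le Q$ outside a compact set. If $v\in D(H)$, $(H-\lambda)v=F\in\GG$ and $\tau(v)>(1+\theta)\sqrt Q$, then $v\in\GG$.
\end{lemma}

\begin{proof}
We may take $v$ real. Let $\tilde\sigma$ be the matrix of Section \ref{iso} for $O=\R^2$. Since $V-\lambda\rho\ge0$, a limit of normalized solutions of Dirichlet problems in large discs gives a positive solution of $\dv(\tilde\sigma\nabla h)=(V-\lambda\rho)h$ in $\R^2$ with $h(0)=1$. By Harnack's inequality,
\begin{equation}\label{h-growth}
|\log h(x)|\le C_1(1+\sqrt Q|x|),\qquad C_1=C_1(K).
\end{equation}
The maximum of $h$ on every circle centered at $0$ is at least $1$. Hence, again by Harnack's inequality, $h\notin L^2$.

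We choose $\delta$ small in terms of $\theta$ and $K$, then $\varepsilon$ small in terms of $\delta$ and $K$, and then let $R$ be large. Put $a=\delta^2$ and $L=\sqrt QR$. Apply the construction of Section \ref{iso} to $v(R\,\cdot)$ in $O=\{|x|>a/4\}$. For large $R$ the map $\chi$ is $(1-\varepsilon)^{-1}$-quasiconformal, so by (Q3) we may assume that $|\chi(x)-x|\le\delta^3$ for $|x|\le3$.

Let $w$ be the function $v$ in the variable $y=\chi(x/R)$, and keep the letter $h$ for the transform of $h$. In $\{a/2<|y|<2\}$ we have
\[
\Delta w-Ww=-F_1,\qquad\Delta h=Wh,\qquad0\le W\le L^2J,
\]
and the $L^q$ norm of $F_1$ there is $O(e^{-cR^2})$ for some $c>0$. Extend $W$ by zero. Let $\zeta$ be a cutoff supported in $\Omega=\{a<|y|<1\}$ and equal to $1$ on $\{2a\le|y|\le1-\delta\}$. We apply Lemma \ref{similarity} to $\zeta w$, with $M=C(K)L^2$.

We claim that $|S(0)|\le L$. Since $\int_\Omega|y|^{-1}<2\pi$, there is $\xi\in C_c^\infty(\{a/2<|y|<2\})$ with $\xi\ge|y|^{-1}\mathbf 1_\Omega$ and $\int\xi<2\pi$. The identity $|\nabla\log h|^2=W-\Delta\log h$ and \eqref{h-growth} give
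\[
\int_\Omega\frac{|\nabla\log h|^2}{|y|}\le\int\xi W-\int(\Delta\xi)\log h\le L^2\int\xi\circ\chi\,dx+O(L).
\]
By (Q3), this is at most $2\pi L^2$ for $\varepsilon$ small and $R$ large. The claim follows from \eqref{S-bounds} and the Cauchy--Schwarz inequality.

The function $P(y)=\overline{S(1/\bar y)}$ is holomorphic in the unit disc, $P(0)=0$, and $\re P=\re S$ on the unit circle. By \eqref{S-bounds} and the Schwarz lemma, $\varphi=\re(S-P)$ satisfies $|\varphi|\le CL$ and
\[
|\varphi|\le CL\delta^\nu\ \text{ for }1-\delta\le|y|\le1,\qquad|\varphi-\re S(0)|\le CL\delta^\nu\ \text{ for }|y|\le4\delta,
\]
with $C=C(K)$. We use \eqref{S-ineq} with $\Psi=y^ne^{-P}$, and estimate the terms with derivatives of $\zeta$ by \eqref{transfer} and Caccioppoli's inequality. This gives
\[
\|h\nabla(w/h)\|_{L^2(\delta/2<|y|<4\delta)}\le e^{CL\delta^\nu+o(L)}\Big((4\delta)^n+(2/\delta)^n\big(e^L[v]_{(1-3\delta)R}+e^{-cR^2}\big)\Big)
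\]
for some $c>0$. If $\delta$ is small and $R$ is large, then $[v]_{(1-3\delta)R}\le e^{-(1+3\theta/4)L}$. Take $n=\lfloor\theta L/(2\log(2/\delta))\rfloor$. Then $(2/\delta)^n\le e^{\theta L/2}$ and, for small $\delta$, $(4\delta)^n\le e^{-\theta L/4}$. The right side is therefore at most $e^{-\theta L/5}$.

We return to the variable $x$, put $r=\delta R$ and use \eqref{h-growth}. For all large $r$,
\[
\|\nabla(v/h)\|_{L^2(r<|x|<3r)}\le C\exp\Big(-\Big(\frac\theta{5\delta}-3C_1\Big)\sqrt Q\,r\Big).
\]
By Poincar\'e's inequality, the mean values of $v/h$ on these overlapping annuli converge to a constant $c_*$, and $\tau(v-c_*h)\ge(\theta/(5\delta)-6C_1)\sqrt Q$. Since $v\in L^2$ and $h\notin L^2$, we must have $c_*=0$. For $\delta$ small we get $\tau(v)>C_0\sqrt{KQ}$, and Corollary \ref{negative} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We keep the notation and normalization of Section \ref{evol}. By \eqref{flat}, Lemma \ref{CT} holds with $\kappa^2=(1+\varepsilon)/(1-\varepsilon)$ and some $R_0$. Let $c$ be the constant of Lemma \ref{apriori}, choose $c_1>0$ with $c_1+4c_1^2<c$, and put $L=c_1R$. For $|\zeta|<1$, $\im\zeta>0$ and $j=0,1$, define the subharmonic functions
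\[
\Phi_j(\zeta)=\frac1{L^2}\Big(\log[\Res(i+L\zeta)u_j]_R+\frac{(R-R_0)L\im\zeta}\kappa\Big).
\]
Lemma \ref{CT} with $t=L\im\zeta/\kappa$ gives
\[
\Phi_0(\zeta)\le\frac{(\im\zeta)^2}{4\alpha},\qquad\Phi_1(\zeta)\le\frac{(\im\zeta)^2}{4\beta}.
\]
For $k=i+L\zeta$ and large $R$, Lemma \ref{apriori} gives $\log[\tilde u(k^2)]_R+RL\le-L^2$. Also $\im k^2=L^2\im\zeta^2+O(L)$. It follows from \eqref{identity} that
\[
\Phi_0(\zeta)\le\frac{(\im\zeta)^2}{4\beta}-\im\zeta^2+O(1/L).
\]
For large $R$ we can thus apply Lemma \ref{onesided} of the Appendix to $\Phi_0$ at the point $\zeta=i(\eta-1)/L$, where $\eta>1$ is fixed. Letting $R\to\infty$, we obtain
\[
\tau\big(\Res(i\eta)u_0\big)\ge(\kappa^{-1}+c_1\epsilon_0)(\eta-1).
\]
The number $c_1\epsilon_0$ depends only on $\alpha,\beta,K$. Fix $0<\theta<\min\{1,c_1\epsilon_0\}$. Choose $\varepsilon$ so small that Lemma \ref{rate} holds and $\kappa^{-1}+c_1\epsilon_0>(1+\theta)\sqrt{1+\varepsilon}$. That lemma, with $Q=(1+\varepsilon)\eta^2+\|V\|_\infty$, shows that $\Res(i\eta)u_0\in\GG$ for all large $\eta$. By Theorem \ref{source}, $u_0=0$.
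\end{proof}

\section{Appendix. A one-sided lemma}

The following is a local, subharmonic version of the Phragm\'en--Lindel\"of argument behind the one-sided HUP of Nazarov \cite{Naz}, on which the proof for step functions in \cite{FGI} also relies.

\begin{lemma}\label{onesided}
Let $\alpha,\beta>0$ and $\alpha\beta>1/16$. There is $\epsilon_0=\epsilon_0(\alpha,\beta)>0$ such that every subharmonic function $\Phi$ in $\{|\zeta|<1,\ \im\zeta>0\}$ with
\[
\Phi(\zeta)\le\min\Big\{\frac{(\im\zeta)^2}{4\alpha},\ \frac{(\im\zeta)^2}{4\beta}-\im\zeta^2+\epsilon_0\Big\}
\]
satisfies $\Phi(it)\le-\epsilon_0t$ for $0<t<\epsilon_0$.
\end{lemma}

\begin{proof}
Let $\vartheta\in(0,\pi/2)$ be given by $\tan^2\vartheta=\beta/\alpha$. The hypothesis $\alpha\beta>1/16$ means that
\[
A_1:=\frac{\sin^2\vartheta}{4\beta}-\sin2\vartheta<-\frac{\cos^2\vartheta}{4\alpha}.
\]
For small $\delta>0$ put $\vartheta'=\vartheta+\pi/2-\delta$ and $A_2=\sin^2\vartheta'/(4\alpha)$. The harmonic polynomial
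\[
P(re^{i\phi})=r^2\,\frac{A_1\sin2(\vartheta'-\phi)+A_2\sin2(\phi-\vartheta)}{\sin2\delta}
\]
satisfies $\Phi\le P+\epsilon_0$ on both sides of the sector $\vartheta<\phi<\vartheta'$. The maximum principle in the part $|\zeta|<1/2$ of this sector gives
\[
\Phi\le P+\epsilon_0+C_\delta|\zeta|^{\pi/(\pi/2-\delta)},
\]
and the last exponent is larger than $2$.

As $\delta\to0$, $P/r^2\to-\infty$ uniformly on the arcs $\Gamma_r=\{re^{i\phi}:|\phi-\vartheta-\pi/4|\le\pi/8\}$. Given $A>0$, we can therefore choose $\delta$, then $r$, and then $\epsilon_0$ so small that $\Phi\le-Ar^2$ on $\Gamma_r$.

In the upper half-disc of radius $r$, the subharmonic function $\Phi-r\im\zeta/(4\alpha)$ is nonpositive. For $0<t<r/2$, the harmonic measure of $\Gamma_r$ at $it$ is at least $ct/r$, with $c=c(\vartheta)>0$. Hence $\Phi(it)\le rt\,(1/(4\alpha)-cA)$. It remains to take $A=1/(2c\alpha)$ and to decrease $\epsilon_0$ if necessary.
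\end{proof}

\end{document}
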